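\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\C}{{\mathbb C}}
\newcommand{\ball}{{\mathbb B}^m}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\fT}{\mathfrak T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kos}{\operatorname{Kos}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Resolutions and the Index of Polynomial Ideals]{Resolutions and an Index Theorem for Arbitrary Polynomial Ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
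\begin{abstract}
We resolve the closure of every polynomial ideal in a weighted Bergman space of the ball by finitely many essentially normal Bergman spaces of vector bundles. We deduce that the $K$-homology class of the quotient module is the boundary of the Baum--Fulton--MacPherson class of its coherent sheaf, and that its commutators satisfy the endpoint weak Schatten estimate.
\end{abstract}
\maketitle

\section{Introduction}

Write $\ball$ for the open unit ball of $\C^m$, $A$ for $\C[z_1,\dots,z_m]$, and $\rho(z)=1-|z|^2$. For $s>-1$, the weighted Bergman space $L^2_{a,s}(\ball)$ consists of the holomorphic functions that are square integrable for $dV_s=\rho^s\,dV$. Let $I$ be a submodule of $A^r$, for instance an ideal of $A$. We denote by $\overline I$ its closure in $L^2_{a,s}(\ball)\otimes\C^r$, by $Q_I$ the quotient Hilbert module, and by $S_1,\dots,S_m$ the coordinate operators on $Q_I$. When $Q_I$ is essentially normal, that is, when all $[S_i^*,S_j]$ are compact, the unital $C^*$-algebra $\fT(Q_I)$ generated by the $S_j$ and the compact operators is an extension
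\[
0\longrightarrow\mathcal K\longrightarrow\fT(Q_I)\longrightarrow C(\sigma^e_I)\longrightarrow0 .
\]
Here $\sigma^e_I$ is the joint essential spectrum. Douglas \cite{Do} posed the problem of identifying the class $[\fT(Q_I)]\in K_1(\sigma^e_I)$ geometrically.

Douglas, Tang and Yu \cite{DTY} identified this class for complete intersections that are smooth and transversal along the sphere; see also \cite{EE,Di} for smooth varieties. Douglas, Jabbari, Tang and Yu \cite{DJTY} treated monomial ideals. They placed $\overline I$ in a finite exact sequence of essentially normal modules of Bergman type, and wrote $[\fT(Q_I)]$ as an alternating sum. Their theorem was carried to other domains, still for monomial ideals, in \cite{JT,Ja}. Very recently, Bruce and Dor-On \cite{BD} and Ding, Fang and Tang \cite{DFT1} proved the homogeneous Arveson--Douglas conjecture, and essential normality was then established for every $I$ in \cite{DFT2}. So the extension always exists. To our knowledge, both its class and the existence of a resolution have remained open for general $I$. We settle both questions here.

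The obstacle is that an algebraic resolution does not stay exact after completion. Already for $I=\langle z_1\rangle\subset\C[z_1,z_2]$, multiplication by $z_1$ on $L^2_{a,s}(\mathbb B^2)$ does not have closed range. However, a computation on monomials shows that it becomes an isomorphism onto $\overline I$ if its source is given the norm
\[
\int_{\mathbb B^2}|g(\zeta)|^2\big(|\zeta_1|^2+\rho(\zeta)\big)\,dV_s(\zeta).
\]
The new weight measures the size of the generator $z_1$ on a Bergman ball around $\zeta$. We will measure all generators and all syzygies of $I$ in this way.

Let $\cF_I=\cO^r/I\cO$ be the coherent analytic sheaf on $\ball$ defined by $I$. Let $Z_I\subset\ball$ be its support, and put $X_I=\overline{Z_I}\cap\partial\ball$. The sections of $\cF_I$ that are square integrable for the local quotient norms form a space $L^2_{a,s}(\cF_I)$, defined in Section \ref{subsec:extension}. Our main result is the following.

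\begin{theorem}\label{thm:main}
Let $I$ be any submodule of $A^r$ and let $s>-1$. There are holomorphically trivial Hermitian vector bundles $E_1,\dots,E_{m+1}$ on $\ball$, independent of $s$, whose Bergman spaces $\cA_i=L^2_{a,s}(E_i)$ are essentially normal Hilbert $A$-modules, and there are bounded module morphisms $\Psi_i$, given by polynomial matrices, such that
\[
0\longrightarrow\cA_{m+1}\xrightarrow{\Psi_{m+1}}\cdots\xrightarrow{\ \Psi_2\ }\cA_1\xrightarrow{\ \Psi_1\ }\overline I\longrightarrow0
\]
is exact. Restriction to $\cF_I$ gives a second exact sequence of bounded module morphisms,
\[
0\longrightarrow\overline I\longrightarrow L^2_{a,s}(\ball)\otimes\C^r\longrightarrow L^2_{a,s}(\cF_I)\longrightarrow0 .
\]
In particular, $\overline I$ consists of all $f\in L^2_{a,s}(\ball)\otimes\C^r$ whose germs lie in $I\cO$.
\end{theorem}

The long sequence runs in the direction opposite to the one in \cite{DJTY}. Section \ref{subsec:tangent} shows that the direct analogue of their complex need not be exact for other ideals.

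Baum, Fulton and MacPherson \cite{BFM2} attach to $\cF_I$ a class $[\cF_I]\in K_0(\overline{Z_I},X_I)$, which we recall in Section \ref{subsec:khom}. Let $\partial:K_0(\overline{Z_I},X_I)\to K_1(X_I)$ be the boundary map. Theorem \ref{thm:main} leads to the solution of the index problem.

\begin{theorem}\label{thm:index}
For every submodule $I\subset A^r$ and every $s>-1$, we have $\sigma^e_I=X_I$ and
\[
[\fT(Q_I)]=\partial[\cF_I]\qquad\text{in }K_1(X_I).
\]
\end{theorem}

The ideal may be non-radical and non-homogeneous, and its variety may be singular on the sphere or tangent to it. The formula is integral, and its torsion part can detect embedded components (Section \ref{subsec:torsion}). It implies that every algebraic exact sequence gives an alternating sum formula, which contains \cite[Theorem 1.2]{DJTY}. It also implies that $[\fT(Q_I)]$ has infinite order whenever $\dim Z_I\ge1$. Guo and Wang \cite{GW} proved nontriviality for graded quotients in two and three variables.

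The resolution also sharpens the known commutator estimates. We write $\mathsf s_k$ for the $k$-th singular value.

\begin{theorem}\label{thm:schatten}
Let $I\subset A^r$ and $s>-1$. The modules $\overline I$ and $Q_I$ are essentially normal. If $\kappa=\dim_\C Z_I\geq1$, then
\[
\mathsf s_k([S_i^*,S_j])=O(k^{-1/\kappa}),\qquad i,j=1,\dots,m .
\]
Otherwise $Q_I$ is finite dimensional.
\end{theorem}

For graded $I$ this estimate is due to \cite{BD,DFT1}. For general $I$, the paper \cite{DFT2} proves membership in the Schatten $p$-class for $p>\dim(A^r/I)$, and obtains the endpoint for one family of examples. That paper also covers the Drury--Arveson space. In the Drury--Arveson and Hardy spaces we obtain Theorem \ref{thm:index} only for graded $I$ (Corollary \ref{cor:graded}).

Our proofs use no theorem of \cite{BD,DFT1,DFT2}, but the construction in Section \ref{sec:resolution} is close to that of \cite{DFT1}. Compactness of rescaled presentations through the Quot scheme, metrics that measure generators on small balls, uniform local division, and a \v Cech--Dolbeault descent all appear there, for high powers of the hyperplane bundle on projective space. Rescaling of ideals at the sphere appears in \cite{DFT2}, and the descent goes back to H\"ormander \cite{Ho}. In \cite{DFT1} the high power overcomes the curvature of the metrics. On the ball with a fixed weight there is no such large parameter. We replace curvature by a growth condition, under which $\dbar$ can be solved for every $s>-1$. The passage from Koszul complexes to $K$-homology follows an idea of Levy \cite{Le1,Le2}; see also \cite{EP}.

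Section \ref{sec:bergman} studies the Bergman spaces from which the resolution is built. Section \ref{sec:resolution} constructs the resolution and proves the three theorems. Section \ref{sec:examples} contains examples.

\section{Generalized Bergman Spaces and Their Toeplitz Operators}\label{sec:bergman}

This section introduces a class of metrics on trivial bundles over $\ball$ and proves three properties of their Bergman spaces. The weight $s>-1$ is fixed. The notation $a\lesssim b$ means $a\le Cb$, with $C$ independent of the points and functions involved.

\subsection{Notations}
For $\zeta\in\ball$, let $\Lambda_\zeta$ be the positive square root of the operator $v\mapsto\rho(\zeta)(v-\langle v,\zeta\rangle\zeta)$ on $\C^m$. Define
\[
\tau_\zeta(w)=\zeta+\Lambda_\zeta w,\qquad
|v|_\zeta^2=|\Lambda_\zeta^{-1}v|^2=\frac{|v|^2}{\rho(\zeta)}+\frac{|\langle v,\zeta\rangle|^2}{\rho(\zeta)^2},\qquad
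R(z,\zeta)=\frac{|1-\langle z,\zeta\rangle|}{\rho(\zeta)} .
\]
Up to constants, $|\cdot|_\zeta$ is the Bergman metric and $d\mu=\rho^{-m-1}dV$ is its volume form. We abbreviate $R(z,\zeta)$ to $R$.

\begin{lemma}\label{lem:geometry}
\begin{enumerate}
\item For $z,\zeta\in\ball$ we have $R\ge\frac12$, $|z-\zeta|_\zeta\le5R$, and $|v|_\zeta\le5R\,|v|_z$ for all $v$.
\item If $|z-\zeta|_\zeta\le\frac14$, then $\frac7{16}\rho(\zeta)\le\rho(z)\le\frac32\rho(\zeta)$, and both $R(z,\zeta)$ and $R(\zeta,z)$ are at most $3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $a=|1-\langle z,\zeta\rangle|$. Since $2\operatorname{Re}(1-\langle z,\zeta\rangle)=\rho(z)+\rho(\zeta)+|z-\zeta|^2$, each of these three terms is at most $2a$. Hence $R\ge\frac12$ and $|\langle z-\zeta,\zeta\rangle|\le\rho(\zeta)+a\le3a$, so $|z-\zeta|_\zeta^2\le2R+9R^2\le13R^2$. If $|v|_z=1$, then $|v|^2$ and $|\langle v,z\rangle|$ are at most $\rho(z)$. Thus $|\langle v,\zeta\rangle|\le4a$ and $|v|_\zeta^2\le2R+16R^2\le20R^2$.

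For (2), put $v=z-\zeta$. Then $|v|^2\le\rho(\zeta)/16$ and $|\langle v,\zeta\rangle|\le\rho(\zeta)/4$. Now use $\rho(z)=\rho(\zeta)-2\operatorname{Re}\langle v,\zeta\rangle-|v|^2$ and $1-\langle z,\zeta\rangle=\rho(\zeta)-\langle v,\zeta\rangle$.
\end{proof}

Let $D(\zeta,\eps)$ be the open ball of radius $\eps$ for the Riemannian distance of this metric, and put $\eps_0=1/60$. In the situation of (2), the norms $|\cdot|_z$ and $|\cdot|_\zeta$ agree within a factor $15$. Therefore
\begin{equation}\label{eq:balls}
\tau_\zeta\big(\tfrac{\eps}{15}\ball\big)\subset D(\zeta,\eps)\subset\tau_\zeta(15\eps\,\ball),\qquad0<\eps\le\eps_0 .
\end{equation}
We will use the Forelli--Rudin estimate \cite[Theorem 2.10]{Zh}: the operator
\begin{equation}\label{eq:FR}
g\longmapsto\int_{\ball}R(\,\cdot\,,\zeta)^{-\sigma}g(\zeta)\,d\mu(\zeta)
\end{equation}
is bounded on $L^2(dV_s)$ if $\sigma>m+(s+1)/2$.

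\begin{definition}\label{def:tempered}
A \emph{tempered bundle} is a finite dimensional vector space $E$ with a smooth family of Hermitian norms $|\cdot|_\zeta$, $\zeta\in\ball$, such that for some $L\ge0$,
\begin{equation}\label{eq:tempered}
|e|_z\lesssim R(z,\zeta)^L\,|e|_\zeta\qquad(e\in E,\ z,\zeta\in\ball).
\end{equation}
The space $L^2_s(E)$ consists of the maps $f:\ball\to E$ with $\|f\|^2=\int|f(\zeta)|_\zeta^2\,dV_s<\infty$. Its closed subspace of holomorphic maps is the Hilbert $A$-module $L^2_{a,s}(E)$.
\end{definition}

We write $|f|$ for the function $|f(\zeta)|_\zeta$. Forms with values in $E$ are measured with the Bergman metric. Taking $\zeta=0$ in \eqref{eq:tempered} shows that a tempered metric is bounded above. By Lemma \ref{lem:geometry}, the norms at any two points of $D(\zeta,\eps_0)$ are uniformly comparable. Together with \eqref{eq:balls} and the mean value inequality, this gives, for holomorphic $f$ and fixed $\eps\le\eps_0$,
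\begin{equation}\label{eq:mean}
\sup_{D(\zeta,\eps/2)}|f|^2\lesssim\int_{D(\zeta,\eps)}|f|^2\,d\mu .
\end{equation}

\subsection{The $\dbar$-equation}
For a large integer $\sigma$, let $P$ be the Bergman projection of the scalar weight $\rho^{\sigma-m-1}$,
\begin{equation}\label{eq:P}
Pf(z)=c\int_{\ball}\Big(\frac{\rho(\zeta)}{1-\langle z,\zeta\rangle}\Big)^{\sigma}f(\zeta)\,d\mu(\zeta).
\end{equation}
It acts on $E$-valued functions coefficientwise. The point of Definition \ref{def:tempered} is that the factor $R^L$ can be absorbed by increasing $\sigma$, with no restriction on $s$.

\begin{proposition}\label{prop:dbar}
Let $E$ be tempered and let $\sigma$ be sufficiently large.
\begin{enumerate}
\item $P$ is a bounded projection of $L^2_s(E)$ onto $L^2_{a,s}(E)$, and $\|f-Pf\|\lesssim\|\dbar f\|$ for smooth $f\in L^2_s(E)$.
\item If $\theta$ is a smooth $\dbar$-closed $E$-valued $(0,q)$-form of finite norm, $q\ge1$, then $\theta=\dbar v$ for a smooth form $v$ with $\|v\|\lesssim\|\theta\|$.
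\end{enumerate}
\end{proposition}
\begin{proof}
Write $\rho=\rho(\zeta)$, $\eta=\zeta-z$ and $x\cdot y=\sum x_jy_j$. Consider the forms
\[
\alpha=\frac{\bar\zeta\cdot d\zeta}{\rho},\qquad
b=\sum_jb_j\,d\zeta_j=\frac{\bar\eta\cdot d\zeta}{\rho}+\frac{(\bar\eta\cdot\zeta)(\bar\zeta\cdot d\zeta)}{\rho^2}.
\]
Then $\sum b_j\eta_j=|\eta|_\zeta^2$ and $1+\bar\zeta\cdot\eta/\rho=(1-\langle z,\zeta\rangle)/\rho$. We apply the weighted Koppelman formula of Berndtsson and Andersson \cite{BA} with the section $b$ and the weight $(1+\bar\zeta\cdot\eta/\rho)^{m-\sigma}$. Its kernel is
\[
G(z,\zeta)=\sum_{k=0}^{m-1}c_k\Big(\frac{\rho}{1-\langle z,\zeta\rangle}\Big)^{\sigma-m+k}
\frac{b\wedge(\dbar b)^{m-1-k}\wedge(\dbar\alpha)^k}{|\eta|_\zeta^{2(m-k)}},
\]
where $\dbar$ acts in both variables and the $c_k$ are constants. Its projection term is \eqref{eq:P}. Put $G\omega(z)=\pm\int_\zeta G(z,\zeta)\wedge\omega(\zeta)$, with a sign depending on the degree. The formula says that every compactly supported smooth $(0,q)$-form satisfies
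\begin{equation}\label{eq:koppelman}
\omega=P\omega+G\dbar\omega\quad(q=0),\qquad\omega=\dbar G\omega+G\dbar\omega\quad(q\ge1).
\end{equation}

To estimate the kernel, we first measure all differentials, including $d\bar z$, by the metric at $\zeta$. The coordinate differentials have length $\lesssim\rho^{1/2}$. The forms $\bar\zeta\cdot d\zeta$, $\zeta\cdot d\bar\zeta$ and $\zeta\cdot d\bar z$ have length $\lesssim\rho$. Moreover $|\eta|\le\rho^{1/2}|\eta|_\zeta$ and $|\bar\eta\cdot\zeta|\le\rho|\eta|_\zeta$. Differentiating term by term, we find
\[
|b|\lesssim|\eta|_\zeta,\qquad|\dbar\alpha|\lesssim1,\qquad|\dbar b|\lesssim1+|\eta|_\zeta\lesssim R .
\]
Hence $|G|\lesssim R^{2m-\sigma}(1+|\eta|_\zeta^{1-2m})$. By Lemma \ref{lem:geometry}(1) and \eqref{eq:tempered}, measuring $d\bar z$ and the value in $E$ at $z$ instead costs at most a factor $R^{m+L}$. So
\[
|G\omega|(z)\lesssim\int R^{L+3m-\sigma}\big(1+|\eta|_\zeta^{1-2m}\big)\,|\omega|(\zeta)\,d\mu(\zeta),\qquad
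|Pf|(z)\lesssim\int R^{L-\sigma}|f|(\zeta)\,d\mu(\zeta).
\]
By \eqref{eq:FR}, the operator $P$ and the part of $G$ where $|\eta|_\zeta\ge\frac14$ are bounded. Where $|\eta|_\zeta<\frac14$, the quantities $R$, $\rho(z)/\rho(\zeta)$ and $|\eta|_z/|\eta|_\zeta$ are bounded above and below. The integrals of $|\eta|_\zeta^{1-2m}$ over this region against $d\mu(z)$ and against $d\mu(\zeta)$ are then uniformly bounded. Schur's test shows that this part of $G$ is bounded as well.

Choose a smooth function $\chi$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The cutoffs $\chi(n\rho)$ have compact support, and their differentials are uniformly bounded in the Bergman metric. Multiplying by them and letting $n\to\infty$ extends \eqref{eq:koppelman} to all smooth $\omega$ such that $\omega$ and $\dbar\omega$ have finite norm. This proves (1), and shows that $\dbar G\theta=\theta$ in (2). Let $v$ be the solution of least norm. If $q\ge2$, it is orthogonal to $\dbar$ of every test form, so it is annihilated by the formal adjoint of $\dbar$. In all degrees, $v$ is therefore smooth by elliptic regularity.
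\end{proof}

\subsection{Essential normality}
Let $T=(T_1,\dots,T_m)$ denote the coordinate multipliers on $L^2_{a,s}(E)$.

\begin{proposition}\label{prop:normal}
If $E$ is tempered, then $A\otimes E$ is dense in $L^2_{a,s}(E)$, and all $[T_i^*,T_j]$ are compact.
\end{proposition}
\begin{proof}
Compactly supported functions are dense in $L^2_s(E)$. The projection $P$ sends them to functions holomorphic near the closed ball, which are uniform limits of polynomials. This proves density.

Let $\Pi$ be the orthogonal projection onto $L^2_{a,s}(E)$, and put $H_jf=(1-\Pi)(\bar z_jf)$. Then $[T_i^*,T_j]=H_j^*H_i$. By Proposition \ref{prop:dbar}(1),
\[
\|H_jf\|\le\|\bar z_jf-P(\bar z_jf)\|\lesssim\|f\,d\bar z_j\|\lesssim\|\rho^{1/2}f\| .
\]
The map $f\mapsto\rho^{1/2}f$ is compact on $L^2_{a,s}(E)$ by Montel's theorem. Hence $H_j$ is compact.
\end{proof}

\subsection{The Koszul complex}
For a commuting tuple $T$ on a Hilbert space $H$, let $\Kos(T-\lambda)$ be the complex $H\otimes\bigwedge^\bullet\C^m$ whose differential $\iota$ is contraction with $T-\lambda$.

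\begin{proposition}\label{prop:koszul}
Let $E$ be tempered and $\lambda\in\ball$. The complex $\Kos(T-\lambda)$ of $L^2_{a,s}(E)$ is exact in positive degrees, and evaluation at $\lambda$ identifies its homology in degree zero with $E$.
\end{proposition}
\begin{proof}
View a $k$-chain as a holomorphic $k$-form $\omega=\sum f_J\,dz_J$. Put $z_t=\lambda+t(z-\lambda)$ and
\[
h\omega=\sum_{j,J}\Big(\int_0^1t^k(\partial_jf_J)(z_t)\,dt\Big)dz_j\wedge dz_J .
\]
Cartan's formula for the vector field $z-\lambda$ gives $\iota h+h\iota=1$ for $k\ge1$, and $\iota hf=f-f(\lambda)$ for $k=0$. It remains to see that $h$ is bounded. We have
\[
|1-\langle z_t,\zeta\rangle|\ge(1-t)(1-|\lambda|),\qquad|1-\langle z,\zeta\rangle|\le|1-\langle z_t,\zeta\rangle|+2(1-t).
\]
Thus $|1-\langle z_t,\zeta\rangle|\gtrsim(1-t)+|1-\langle z,\zeta\rangle|$, with a constant depending on $\lambda$, and
\[
\int_0^1|1-\langle z_t,\zeta\rangle|^{-\sigma-1}dt\lesssim|1-\langle z,\zeta\rangle|^{-\sigma}.
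\]
Differentiating $f=Pf$, we obtain $\big|\int_0^1t^k(\partial_jf)(z_t)\,dt\big|_z\lesssim\int R^{L-\sigma}|f|\,d\mu$. Now apply \eqref{eq:FR}.
\end{proof}

\section{Resolutions of Polynomial Ideals}\label{sec:resolution}

We first construct the complex of Theorem \ref{thm:main}. We then prove its exactness locally and globally. The last two subsections deduce Theorems \ref{thm:schatten} and \ref{thm:index}.

\subsection{Construction of the Hilbert modules and morphisms}
Let $A_{\le d}$ denote the polynomials of degree at most $d$. Put $U_0=\C^r$ and $U_i=A^r_{\le d}\otimes(A_{\le1})^{\otimes(i-1)}$ for $i\ge1$. An element of $U_i$ is a $\C^r$-valued polynomial in $i$ vector variables. Let $\psi_i(z):U_i\to U_{i-1}$ substitute $z$ for the last variable. For a subspace $J\subset U_1$, define $E_0(J)=\C^r$, $E_1(J)=J$, and
\[
E_{i+1}(J)=\{e\in E_i(J)\otimes A_{\le1}:\ \psi_i(z)\psi_{i+1}(z)e=0\text{ for all }z\}.
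\]
An invertible affine map $\tau$ of $\C^m$ acts on $U_i$ by composition in every variable, and
\begin{equation}\label{eq:equivariance}
\tau^*E_i(J)=E_i(\tau^*J),\qquad\psi_i(w)\,\tau^*=\tau^*\,\psi_i(\tau w).
\end{equation}

\begin{lemma}\label{lem:quot}
There are an integer $d$ and a compact subset $\cG$ of a Grassmannian of $U_1$ with the following properties.
\begin{enumerate}
\item The space $I_{\le d}=I\cap A^r_{\le d}$ generates $I$ and belongs to $\cG$, and $\cG$ is invariant under invertible affine maps.
\item For $J\in\cG$, the space $E_i(J)$ has dimension independent of $J$ and depends continuously on $J$. It is zero for $i>m+1$.
\item For $J\in\cG$, the complex of sheaves $(\cO\otimes E_\bullet(J),\psi_\bullet)$ on $\C^m$ is exact in positive degrees.
\end{enumerate}
\end{lemma}
\begin{proof}
Homogenizing all elements of $I$ gives a subsheaf of $\cO^r_{\mathbb P^m}$ whose sections of degree $n$ are $I_{\le n}$. Consider all algebraic coherent subsheaves $\mathcal J\subset\cO^r_{\mathbb P^m}$ with the same Hilbert polynomial. By the theorems of Grothendieck and Mumford \cite{Ni}, they are the points of a projective scheme, they are all $d$-regular for a single $d$, and $\mathcal J\mapsto H^0(\mathcal J(d))$ is a morphism to a Grassmannian. Let $\cG$ be its image, where forms of degree $d$ are identified with $A_{\le d}$. This set is compact. It is affinely invariant because affine maps extend to automorphisms of $\mathbb P^m$.

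By regularity, the graded module $M=\bigoplus_{n\ge d}H^0(\mathcal J(n))$ is generated by $J=H^0(\mathcal J(d))$, its Hilbert function is independent of $\mathcal J$, and its minimal free resolution is linear \cite{EG}. The resolution has length at most $m$, since $M$ is torsion free. The ranks in a linear resolution are determined by the Hilbert function. Each term after the first is generated by the linear syzygies of the preceding map, so the successive spaces of generators are $E_1(J),E_2(J),\dots$. These spaces are, inductively, kernels of continuous families of linear maps of constant rank, so they vary continuously. Setting the homogenizing variable equal to $1$ and tensoring with $\cO$ are both exact operations. This gives (3), and shows that $I_{\le d}$ generates $I$.
\end{proof}

Put $E_i=E_i(I_{\le d})$. Fix Hermitian norms $\|\cdot\|$ on the spaces $U_i$, standard on $U_0$, and define
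\[
|e|_\zeta=\|\tau_\zeta^*e\|,\qquad e\in E_i .
\]

\begin{lemma}\label{lem:bounded}
Each $E_i$ is a tempered bundle, and $|\psi_i(\zeta)e|_\zeta\lesssim|e|_\zeta$.
\end{lemma}
\begin{proof}
The affine map $\tau_\zeta^{-1}\tau_z(w)=\Lambda_\zeta^{-1}(z-\zeta)+\Lambda_\zeta^{-1}\Lambda_zw$ has coefficients bounded by $5R$, by Lemma \ref{lem:geometry}. Since $\tau_z^*e=(\tau_\zeta^{-1}\tau_z)^*\tau_\zeta^*e$, condition \eqref{eq:tempered} holds with $L=d+i$. By \eqref{eq:equivariance}, $|\psi_i(\zeta)e|_\zeta=\|\psi_i(0)\tau_\zeta^*e\|$, which gives the second claim.
\end{proof}

We set $\cA_i=L^2_{a,s}(E_i)$ and $(\Psi_if)(z)=\psi_i(z)f(z)$. Thus $\cA_0=L^2_{a,s}(\ball)\otimes\C^r$. By Proposition \ref{prop:normal} and Lemma \ref{lem:bounded}, $(\cA_\bullet,\Psi_\bullet)$ is a complex of essentially normal Hilbert modules with bounded morphisms.

\subsection{Local division}
The next lemma plays the role of \cite[Theorem C]{DFT1}. We derive it from Douady's theorem on privileged neighborhoods \cite[\S7]{Dou}, in the following form. Suppose that a finite complex of free analytic sheaves near $0$ is exact in positive degrees. Then $0$ has arbitrarily small compact polycylinder neighborhoods $\Delta$ such that the induced complex of Banach spaces, consisting of functions continuous on $\Delta$ and holomorphic inside, is exact in positive degrees and has closed range in degree zero.

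\begin{lemma}\label{lem:division}
For every $\eps\in(0,\eps_0]$ there are $\eps'\in(0,\eps]$ and $C$ with the following property. Let $\zeta\in\ball$ and $i\ge1$, and let $f:D(\zeta,\eps)\to E_{i-1}$ be a bounded holomorphic map whose germs lie in the image of $\psi_i$. Then there is a holomorphic $g:D(\zeta,\eps')\to E_i$ with $\psi_ig=f$ and $\sup|g|\le C\sup|f|$.
\end{lemma}
\begin{proof}
Replace $f$ by $w\mapsto\tau_\zeta^*f(\tau_\zeta w)$. By \eqref{eq:balls} and \eqref{eq:equivariance}, it suffices to prove the same statement for the complexes $E_\bullet(J)$, uniformly in $J\in\cG$, with the constant norms $\|\cdot\|$ and with Euclidean balls about $0$. Let $B$ be the ball on which $f$ is given. Since $\cG$ is compact, it suffices to treat $J$ near a fixed $J_0$.

Choose $\Delta\subset B$ for $E_\bullet(J_0)$ by Douady's theorem. Let $\alpha$ and $\beta$ be the maps of Banach spaces induced by $\psi_{i+1}$ and $\psi_i$. Then $\operatorname{ran}\alpha=\ker\beta$, and $\operatorname{ran}\beta$ is closed. By the open mapping theorem there is $C$ such that every $y$ admits an $x$ with
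\[
\|x\|\le C\|y\|,\qquad\|y-\alpha x\|\le C\|\beta y\| .
\]
For $J$ near $J_0$, identify $E_\bullet(J)$ with $E_\bullet(J_0)$ by orthogonal projection. The maps $\alpha',\beta'$ belonging to $J$ are then within $1/(4C)$ of $\alpha,\beta$, and $\beta'\alpha'=0$. So $y_1=y-\alpha'x$ satisfies
\[
\beta'y_1=\beta'y,\qquad\|y_1\|\le C\|\beta'y\|+\tfrac12\|y\| .
\]
Iterating, we see that every element $\beta'y$ has a preimage of norm at most $3C\|\beta'y\|$. Finally, $f|_\Delta$ belongs to the range of $\beta'$, by Cartan's Theorem B on $B$.
\end{proof}

\subsection{Extension of sections}\label{subsec:extension}
For $i\ge0$, let $\mathcal C_i$ be the cokernel sheaf of $\psi_{i+1}$ on $\ball$. Thus $\mathcal C_0=\cF_I$. For $\eps\le\eps_0$ and a global section $u$ of $\mathcal C_i$, define
\[
\nu_\eps(u,\zeta)^2=\min_g\int_{D(\zeta,\eps)}|g|^2\,d\mu,\qquad
\|u\|_\eps^2=\int_{\ball}\nu_\eps(u,\zeta)^2\,dV_s(\zeta),
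\]
where $g$ runs over the holomorphic maps $D(\zeta,\eps)\to E_i$ that represent $u$. Sections of a coherent subsheaf are closed under locally uniform limits. By Montel's theorem, the minimum is therefore attained and is lower semicontinuous in $\zeta$. We let $L^2_{a,s}(\cF_I)$ be the space of sections of $\cF_I$ with $\|u\|_{\eps_0}<\infty$. Its definition involves only $\cF_I$ as a quotient of $\cO^r$, and only balls that meet $Z_I$ contribute to the norm.

\begin{proposition}\label{prop:extension}
Fix $\eps\le\eps_0$. Every section $u$ of $\mathcal C_i$ with $\|u\|_\eps<\infty$ is represented by some $f\in\cA_i$ with $\|f\|\lesssim\|u\|_\eps$.
\end{proposition}
\begin{proof}
We omit the subscripts on $\psi$. Put $r_0=\eps/4$. For $q=1,\dots,m$, let $r_q$ be the radius that Lemma \ref{lem:division} assigns to $r_{q-1}/2$. Put $\gamma=r_m/4$, and let $\Gamma\subset\ball$ be a maximal $\gamma/2$-separated set. The balls $D(a,\eps_0)$, $a\in\Gamma$, have bounded overlap. Moving one bump function by automorphisms of $\ball$ and normalizing, we obtain a smooth partition of unity $\{\chi_a\}$ with $\operatorname{supp}\chi_a\subset D(a,\gamma)$ and $|\dbar\chi_a|\lesssim1$.

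\smallskip\noindent\textbf{Step 1: local lifts.}
For $a\in\Gamma$, choose $\zeta_a\in D(a,\gamma)$ at which $\nu_\eps(u,\cdot)^2$ does not exceed its $dV_s$-average over that ball. Let $g_a$ be the minimizer at $\zeta_a$, and put $M_a=\sup_{D(a,r_0)}|g_a|$. By \eqref{eq:mean} and bounded overlap,
\begin{equation}\label{eq:sum}
\sum_a\rho(a)^{s+m+1}M_a^2\lesssim\|u\|_\eps^2 .
\end{equation}
For $1\le q\le m$, consider the tuples $(a_0,\dots,a_q)$ for which the balls $D(a_j,\gamma)$ have a common point. We construct holomorphic maps $g_{a_0\dots a_q}:D(a_0,r_q)\to E_{i+q}$ with
\begin{equation}\label{eq:cech}
\psi g_{a_0\dots a_q}=\sum_{j=0}^q(-1)^jg_{a_0\dots\widehat{a_j}\dots a_q},\qquad\sup|g_{a_0\dots a_q}|\lesssim\sum_jM_{a_j}.
\end{equation}
Suppose this is done for shorter tuples. The alternating sum is defined on $D(a_0,r_{q-1}/2)$, because $2\gamma\le r_{q-1}/2$. Its germs lie in the image of $\psi$. For $q=1$ this holds because $g_{a_0}$ and $g_{a_1}$ both represent $u$. For $q\ge2$ the sum is annihilated by $\psi$, by \eqref{eq:cech} for $q-1$, and we use Lemma \ref{lem:quot}(3). Lemma \ref{lem:division} now supplies $g_{a_0\dots a_q}$.

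\smallskip\noindent\textbf{Step 2: passage to forms.}
For $0\le q\le m$, define a smooth $(0,q)$-form with values in $E_{i+q}$ by
\[
\omega_q=\sum g_{a_0\dots a_q}\,\chi_{a_0}\,\dbar\chi_{a_1}\wedge\dots\wedge\dbar\chi_{a_q}.
\]
By \eqref{eq:sum} and \eqref{eq:cech}, $\|\omega_q\|\lesssim\|u\|_\eps$. Apply $\psi$ and substitute \eqref{eq:cech}. The terms with $j\ge1$ disappear because $\sum_a\dbar\chi_a=0$. The term with $j=0$ gives
\[
\psi\omega_q=\dbar\omega_{q-1},\qquad1\le q\le m .
\]

\smallskip\noindent\textbf{Step 3: descent.}
Put $v_m=0$. Suppose that $v_q$ is a smooth $E_{i+q+1}$-valued $(0,q)$-form with $\|v_q\|\lesssim\|u\|_\eps$ such that $\theta_q=\omega_q-\psi v_q$ is $\dbar$-closed. This holds for $q=m$ for reasons of degree. If $q\ge1$, Proposition \ref{prop:dbar}(2) gives a smooth $v_{q-1}$ with $\dbar v_{q-1}=\theta_q$ and $\|v_{q-1}\|\lesssim\|u\|_\eps$. Then
\[
\dbar(\omega_{q-1}-\psi v_{q-1})=\psi\omega_q-\psi\theta_q=\psi\psi v_q=0,
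\]
so the induction continues. At the end, $f=\omega_0-\psi v_0$ is holomorphic and $\|f\|\lesssim\|u\|_\eps$.

It remains to check that $f$ represents $u$. On $D(a,\gamma)$ we have $f-g_a=\psi h$, where $h=\sum_b\chi_bg_{ab}-v_0$ is smooth. Take Taylor series at a point and keep the purely holomorphic terms. This shows that $f-g_a$ lies in the image of $\psi$ over formal power series. The completion of the ring of convergent series is faithfully flat, so the germ of $f-g_a$ lies in the analytic image.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $i\ge1$, and let $f\in\cA_{i-1}$ have all its germs in the image of $\psi_i$. The map $\psi_i$ identifies $\mathcal C_i$ with this image sheaf, so $f$ corresponds to a section $u$ of $\mathcal C_i$. Let $\eps'$ be the radius that Lemma \ref{lem:division} assigns to $\eps_0/2$. That lemma and \eqref{eq:mean} give
\[
\nu_{\eps'}(u,\zeta)^2\lesssim\int_{D(\zeta,\eps_0)}|f|^2\,d\mu .
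\]
By Fubini's theorem, $\|u\|_{\eps'}\lesssim\|f\|$. Proposition \ref{prop:extension} yields $g\in\cA_i$ with $\Psi_ig=f$ and $\|g\|\lesssim\|f\|$.

For $i\ge2$, this and Lemma \ref{lem:quot}(3) prove that $\operatorname{ran}\Psi_i=\ker\Psi_{i-1}$. For $i=1$, it shows that $\operatorname{ran}\Psi_1$ is the closed subspace of all $f\in\cA_0$ whose germs lie in $I\cO$. Since $A\otimes E_1$ is dense in $\cA_1$ and $\Psi_1(A\otimes E_1)=I$, this subspace is $\overline I$. So the first sequence is exact.

The restriction map $\cA_0\to L^2_{a,s}(\cF_I)$ is bounded by Fubini's theorem, and we have just seen that its kernel is $\overline I$. By Proposition \ref{prop:extension} with $i=0$, it is onto, and the induced map on $Q_I$ has a bounded inverse. \qed

\subsection{Proof of Theorem \ref{thm:schatten}}
Let $T_j$ be the coordinate multipliers on $\cA_0$, let $\Pi_Q$ be the orthogonal projection onto $\overline I^\perp\cong Q_I$, and put $Y_j=\Pi_QT_j^*|_{\overline I}$. With $N=\sum z_l\partial_l$ and $t=m+1+s$, a computation on monomials gives
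\begin{equation}\label{eq:adjoint}
T_j^*=(N+t)^{-1}\partial_j,\qquad[T_i^*,T_j]=(N+t)^{-1}(\delta_{ij}-T_jT_i^*).
\end{equation}
Since $\overline I$ is invariant,
\begin{equation}\label{eq:compress}
[S_i^*,S_j]=\Pi_Q[T_i^*,T_j]|_{Q_I}-Y_iY_j^* .
\end{equation}
As in \cite{Sh,DFT2}, we will count singular values with a Hilbert function. Put $V_n=\Pi_QA^r_{\le n}$.

\smallskip\noindent\textbf{Step 1: the dimension of $V_n$.}
By Theorem \ref{thm:main}, the module $M=A^r/(A^r\cap\overline I)$ embeds in the sections of $\cF_I$. Let $\mathfrak p$ be an associated prime of $M$, the annihilator of some $x\ne0$. Then $\mathfrak p$ vanishes at every point where the germ of $x$ is nonzero. So the irreducible variety of $\mathfrak p$ meets $\ball$, and its part in $\ball$ lies in $Z_I$. Hence $\dim M\le\dim Z_I$. If $Z_I$ is finite, then $M$ is finite dimensional, and so is $Q_I$, in which it is dense. Otherwise $\dim V_n\lesssim n^\kappa$ for $n\ge1$.

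\smallskip\noindent\textbf{Step 2: approximation.}
We claim that
\begin{equation}\label{eq:approx}
\operatorname{dist}(Y_jf,V_n)\lesssim n^{-1/2}\|f\|,\qquad f\in\overline I .
\end{equation}
Write $f=\Psi_1g$ with $\|g\|\lesssim\|f\|$. For each $\zeta$, the value $g_\zeta=g(\zeta)\in I_{\le d}$ is a vector polynomial, and $f(\zeta)=g_\zeta(\zeta)$. Let $k(z,\zeta)$ be the kernel in \eqref{eq:P}, with $\sigma$ large, and put
\[
F(z,\zeta)=k(z,\zeta)\big(g_\zeta(\zeta)-g_\zeta(z)\big),\qquad h=P(\bar z_jf)-\Psi_1P(\bar z_jg).
\]
Then $\int F\,d\mu(\zeta)=Pf-\Psi_1Pg=0$ and $\int\bar\zeta_jF\,d\mu(\zeta)=h$. Differentiating both identities gives
\[
\partial_lh(z)=\int(\bar\zeta_j-\bar z_j)\,\partial_{z_l}F(z,\zeta)\,d\mu(\zeta).
\]
Write $g_\zeta=(\tau_\zeta^*g_\zeta)\circ\tau_\zeta^{-1}$. From Lemma \ref{lem:geometry} and $\|\Lambda_\zeta^{-1}\|=\rho(\zeta)^{-1}$ we obtain
\[
|g_\zeta(z)|+\rho(\zeta)|\nabla g_\zeta(z)|\lesssim R^d|g_\zeta|_\zeta,\qquad
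|k|+\rho(\zeta)|\nabla_zk|\lesssim R^{-\sigma},\qquad|\zeta-z|\le5R\,\rho(\zeta)^{1/2}.
\]
Therefore $|Nh|(z)\lesssim\int R^{d+1-\sigma}\rho^{-1/2}|g|\,d\mu$. By \eqref{eq:FR} for the weight $s+1$,
\[
\int|Nh|^2\,dV_{s+1}\lesssim\|g\|^2\lesssim\|f\|^2 .
\]
Let $h_n$ be the homogeneous parts of $h$. Polar coordinates give $\int|h_n|^2dV_{s+1}=\frac{s+1}{n+t}\|h_n\|^2$, so $\sum_nn\|h_n\|^2\lesssim\|f\|^2$. Thus $h$ is within $Cn^{-1/2}\|f\|$ of $A^r_{\le n}$.

The first formula in \eqref{eq:adjoint}, for the weight of $P$, reads $P(\bar z_jf)=(N+\sigma)^{-1}\partial_jf$. Consequently
\[
T_j^*f=\Psi_1P(\bar z_jg)+h+(\sigma-t)(N+\sigma)^{-1}T_j^*f .
\]
The first term lies in $\overline I$, and the last is within $Cn^{-1}\|f\|$ of $A^r_{\le n}$. This proves \eqref{eq:approx}.

\smallskip\noindent\textbf{Step 3: conclusion.}
Steps 1 and 2 give $\mathsf s_k(Y_j)=O(k^{-1/(2\kappa)})$. In particular $[\Pi_Q,T_j]$ is compact, so $\overline I$ and $Q_I$ are essentially normal. By \eqref{eq:adjoint}, the operator $\Pi_Q[T_i^*,T_j]$ maps the unit ball to within $C/n$ of $V_n$, so its singular values are $O(k^{-1/\kappa})$. The theorem follows from \eqref{eq:compress}. \qed

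\subsection{The $K$-homology class}\label{subsec:khom}
We abbreviate $Z_I$ and $X_I$ to $Z$ and $X$, and begin with the spectrum.

\begin{proposition}\label{prop:spectrum}
The complex $\Kos(S-\lambda)$ is exact for $\lambda\notin\ball\cup X$, and $\sigma^e_I=X$.
\end{proposition}
\begin{proof}
Let $\lambda\notin\ball\cup X$. The function $\ell(z)=\langle\lambda-z,\lambda\rangle$ has no zero in the closed ball other than possibly $\lambda$. The closure of the union of all balls $D(\zeta,\eps_0)$ that meet $Z$ intersects the sphere only in $X$. So $1/\ell$ is bounded on this union, and it multiplies $L^2_{a,s}(\cF_I)$ boundedly. By Theorem \ref{thm:main}, the operator $\ell(S)=\sum\bar\lambda_j(\lambda_j-S_j)$ is invertible. Hence $\Kos(S-\lambda)$ is contractible and $\lambda\notin\sigma^e_I$.

The operators $1-\sum T_j^*T_j$ and $[\Pi_Q,T_j]$ are compact, so $\sigma^e_I\subset\partial\ball$. Thus $\sigma^e_I\subset X$. Conversely, let $\lambda_n\in Z$ tend to $\lambda\in X$. Choose unit vectors $e_n\in\C^r$ orthogonal to $\{p(\lambda_n):p\in I\}$. The normalized reproducing kernels at $\lambda_n$, tensored with $e_n$, lie in $\overline I^\perp$ and tend weakly to zero. They are joint eigenvectors of $S^*$ with eigenvalues $\bar\lambda_n$. Hence $\lambda\in\sigma^e_I$.
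\end{proof}

We recall three standard facts. Below, $K^*$ is representable $K$-theory and degrees are taken modulo $2$.

\smallskip\noindent(a) A norm continuous family of finite complexes of Hilbert spaces with finite dimensional homology, parametrized by $\Omega$ and exact over an open subset $\Omega'$, has an index in $K^0(\Omega,\Omega')$. Two such families have the same index if a continuous chain map between them is a quasi-isomorphism at every point \cite{Se}.

\smallskip\noindent(b) For compact semialgebraic sets $Y'\subset Y\subset\C^m$, the slant product with the Bott element gives the Alexander duality isomorphisms
\[
\mathsf D:K_j(Y,Y')\longrightarrow K^j(\C^m\setminus Y',\,\C^m\setminus Y).
\]
They are natural for inclusions and turn boundary maps into coboundary maps. This involves a universal sign, and we normalize $\partial$ so that the sign is $+1$.

\smallskip\noindent(c) On $K_1(Y)=\operatorname{Ext}(Y)$ the slant product is an index of families \cite{BDF,KKS}. Explicitly, let $S$ be a commuting essentially normal tuple with essential spectrum in $Y$. Then the complexes $\Kos(S-\lambda)$, $\lambda\notin Y$, have an index $\operatorname{ind}S\in K^0(\C^m\setminus Y)$, and
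\[
\mathsf D[S]=\delta(\operatorname{ind}S),\qquad\delta:K^0(\C^m\setminus Y)\to K^1(\C^m,\C^m\setminus Y).
\]
This description of $[S]$ is the starting point of \cite{Le1}.

\smallskip
Put $\Omega=\C^m\setminus X$. The set $Z$ is closed in $\Omega$, so duality and excision give
\begin{equation}\label{eq:excision}
K_0(\overline Z,X)\cong K^0(\Omega,\Omega\setminus Z)\cong K^0(\ball,\ball\setminus Z).
\end{equation}
A finite free resolution of $\cF_I$ is a complex of vector bundles on $\ball$ that is exact off $Z$. By definition, $[\cF_I]$ is the element that corresponds to this complex under \eqref{eq:excision}. It is independent of the resolution, and additive in short exact sequences \cite{BFM2}.

\begin{proof}[Proof of Theorem \ref{thm:index}]
The essential spectrum was found in Proposition \ref{prop:spectrum}. For $\lambda\in\ball$, let $\mathcal T(\lambda)$ be the total complex of the double complex $\cA_\bullet\otimes\bigwedge^\bullet\C^m$, whose differentials are $\Psi_\bullet$ and the Koszul differential at $\lambda$. The quotient map $\cA_0\to Q_I$ and evaluation at $\lambda$ define chain maps
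\[
\Kos(S-\lambda)\longleftarrow\mathcal T(\lambda)\longrightarrow\big(E_\bullet,\psi_\bullet(\lambda)\big),
\]
which are norm continuous in $\lambda$. The left one is a quasi-isomorphism by Theorem \ref{thm:main}. The right one is a quasi-isomorphism by Proposition \ref{prop:koszul}. The complex on the right comes from a free resolution of $\cF_I$, and it is exact for $\lambda\notin Z$.

Together with Proposition \ref{prop:spectrum}, this shows that the family $\Kos(S-\lambda)$, $\lambda\in\Omega$, is exact off $Z$. It therefore has an index $\xi\in K^0(\Omega,\Omega\setminus Z)$, whose image in $K^0(\Omega)$ is $\operatorname{ind}S$. By (a), the restriction of $\xi$ to $(\ball,\ball\setminus Z)$ is the class of $(E_\bullet,\psi_\bullet)$. By \eqref{eq:excision}, $\xi=\mathsf D[\cF_I]$. The coboundary of the triple $(\C^m,\Omega,\Omega\setminus Z)$ is restriction to $K^0(\Omega)$ followed by $\delta$. So (b) and (c) give
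\[
\mathsf D\,\partial[\cF_I]=\delta(\operatorname{ind}S)=\mathsf D[\fT(Q_I)] .
\]
Since $\mathsf D$ is an isomorphism, the theorem follows.
\end{proof}

The case $I=0$ shows that our sign convention is the one in which the Toeplitz extension of the ball is the boundary of its fundamental class. We now draw three consequences.

\begin{corollary}\label{cor:additive}
The class $[\fT(Q_I)]$ depends only on the $A$-module $A^r/I$, and not on $s$. If
\[
0\longrightarrow A^{r_0}/I_0\longrightarrow\cdots\longrightarrow A^{r_k}/I_k\longrightarrow0
\]
is an exact sequence of $A$-modules, then $\sum_j(-1)^j[\fT(Q_{I_j})]=0$ in $K_1(X_{I_0}\cup\dots\cup X_{I_k})$. In particular, if $A^r/I$ has a filtration with quotients $A/\mathfrak p_1,\dots,A/\mathfrak p_l$, then $[\fT(Q_I)]=\sum_j[\fT(Q_{\mathfrak p_j})]$ in $K_1(X_I)$.
\end{corollary}
\begin{proof}
Tensoring with $\cO$ is exact, the class $[\cF]$ is additive, and $\partial$ is natural for inclusions.
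\end{proof}

Let $\operatorname{td}(\cF_I)\in H_{\rm even}(\overline Z,X;\mathbb Q)$ be the Chern character of $[\cF_I]$. This is the Riemann--Roch class of \cite{BFM1}, restricted to the ball. Its component of top degree is $\sum n_j[Z_j]$, where the $Z_j$ are the irreducible components of $Z$ of maximal dimension and $n_j\geq1$ is the multiplicity of $\cF_I$ along $Z_j$.

\begin{corollary}\label{cor:nontrivial}
We have $\operatorname{ch}[\fT(Q_I)]=\partial\operatorname{td}(\cF_I)$. If $\kappa=\dim Z\ge1$, then $[\fT(Q_I)]$ has infinite order and determines the multiplicities $n_j$.
\end{corollary}
\begin{proof}
The Chern character commutes with $\partial$, which gives the formula. The classes $[Z_j]$ form a basis of $H_{2\kappa}(\overline Z,X;\mathbb Q)$. So it suffices to show that $\partial$ is injective on this group, and for this that $H_{2\kappa}(\overline Z;\mathbb Q)=0$. Let $V$ be the Zariski closure of $Z$, an affine variety of dimension $\kappa$. It can be triangulated with $\overline Z$ as a subcomplex, so $H_{2\kappa}(\overline Z)$ injects into $H_{2\kappa}(V)$. The latter group is zero, because $V$ has no compact component of positive dimension.
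\end{proof}

\begin{corollary}\label{cor:graded}
If $I$ is graded, then Theorem \ref{thm:index} holds in the space with reproducing kernel $(1-\langle z,w\rangle)^{-t'}$ for every $t'>0$. This includes the Drury--Arveson and Hardy spaces.
\end{corollary}
\begin{proof}
On homogeneous polynomials of degree $n$, the norm of this space is a scalar multiple of the norm of $L^2_{a,s}(\ball)$. Rescaling each degree gives a unitary between the two spaces that matches the two closures of $I$. On degree $n$, it changes the coordinate multipliers by the factor $\sqrt{(n+t)/(n+t')}$, which tends to $1$. So the two quotient tuples are unitarily equivalent modulo compact operators.
\end{proof}

\section{Examples}\label{sec:examples}

We illustrate the index formula on three kinds of ideals.

\subsection{Monomial ideals}
Let $I$ be a monomial ideal. The modules in the sequence of \cite{DJTY} are finite sums of quotients by monomial ideals, and the polynomial parts of that sequence are exact. Corollary \ref{cor:additive} therefore recovers the alternating sum in \cite[Theorem 1.2]{DJTY}.

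It also evaluates the sum. The module $A/I$ has a filtration with quotients $A/\mathfrak p$, where each $\mathfrak p\supset I$ is generated by variables. A minimal prime of $I$ occurs $n_{\mathfrak p}=\operatorname{length}(A/I)_{\mathfrak p}$ times. For any other $\mathfrak p$, the sphere $X_{\mathfrak p}$ is empty or contracts inside a larger sphere in $X_I$, so it contributes zero. Hence
\[
[\fT(Q_I)]=\sum_{\mathfrak p\text{ minimal}}n_{\mathfrak p}\,[X_{\mathfrak p}]\qquad\text{in }K_1(X_I),
\]
where $[X_{\mathfrak p}]$ is the fundamental class of the coordinate sphere.

\subsection{The ideal $\langle z_1q,z_2q\rangle\subset\C[z_1,z_2,z_3]$, where $q=z_1z_3-z_2^2$}\label{subsec:torsion}
This ideal $I$ defines the quadric cone with an embedded line. Multiplication by $q$ gives an exact sequence
\[
0\longrightarrow A/\langle z_1,z_2\rangle\longrightarrow A/I\longrightarrow A/\langle q\rangle\longrightarrow0 .
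\]
So $[\fT(Q_I)]-[\fT(Q_{\langle q\rangle})]$ is the class of the circle $\{(0,0,e^{i\theta})\}$ in $K_1(X_I)$. The parametrization $(u,v)\mapsto(u^2,uv,v^2)$ identifies $X_I$ with $\mathbb{RP}^3$. The circle lifts to a path that is not closed, so it generates $H_1(X_I)=\mathbb Z/2$. For a three-dimensional complex, $H_1$ injects into $K_1$. The two extensions are therefore inequivalent, and their difference has order two. In particular, no Fredholm index of a matrix symbol distinguishes them.

\subsection{The ideal $\langle z_2\rangle\cap\langle z_2-(1-z_1)^2\rangle\subset\C[z_1,z_2]$}\label{subsec:tangent}
Call the two ideals $I_1$ and $I_2$, and put $I=I_1\cap I_2$. Their curves meet only at $(1,0)\in\partial\mathbb B^2$, so $Q_{I_1+I_2}=0$. The analogue of the complex in \cite{DJTY} is
\[
0\longrightarrow\overline I\longrightarrow L^2_{a,s}(\mathbb B^2)\longrightarrow Q_{I_1}\oplus Q_{I_2}\longrightarrow0 .
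\]
It is not exact. Indeed, the normalized reproducing kernels at $(x,0)$ and $(x,(1-x)^2)$ lie in $\overline{I_1}^\perp$ and $\overline{I_2}^\perp$ respectively, and their inner product tends to $1$ as $x\uparrow1$. So the adjoint of the map to $Q_{I_1}\oplus Q_{I_2}$ is not bounded below, and the map is not onto. The resolution of Theorem \ref{thm:main} still exists, and Corollary \ref{cor:additive} still gives
\[
[\fT(Q_I)]=[\fT(Q_{I_1})]+[\fT(Q_{I_2})]\qquad\text{in }K_1(X_I).
\]

\begin{thebibliography}{99}
\bibitem{BFM1} P. Baum, W. Fulton and R. MacPherson, \emph{Riemann--Roch for singular varieties}, Publ. Math. IH\'ES 45 (1975).
\bibitem{BFM2} P. Baum, W. Fulton and R. MacPherson, \emph{Riemann--Roch and topological $K$-theory for singular varieties}, Acta Math. 143 (1979).
\bibitem{BA} B. Berndtsson and M. Andersson, \emph{Henkin--Ramirez formulas with weight factors}, Ann. Inst. Fourier 32 (1982).
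\bibitem{BDF} L. G. Brown, R. G. Douglas and P. A. Fillmore, \emph{Extensions of $C^*$-algebras and $K$-homology}, Ann. of Math. 105 (1977).
\bibitem{BD} C. Bruce and A. Dor-On, \emph{A proof of the Arveson--Douglas conjecture}, arXiv:2611.37464.
\bibitem{Di} L. Ding, \emph{Essential normality of quotient submodules over strongly pseudoconvex finite manifolds}, arXiv:2405.11929.
\bibitem{DFT1} L. Ding, X. Fang and X. Tang, \emph{The homogeneous Arveson--Douglas theorem}, arXiv:2611.41335.
\bibitem{DFT2} L. Ding, X. Fang and X. Tang, \emph{Essential normality and Schatten estimates for polynomial submodules of the Drury--Arveson shift}, arXiv:2612.05981.
\bibitem{Dou} A. Douady, \emph{Le probl\`eme des modules pour les sous-espaces analytiques compacts d'un espace analytique donn\'e}, Ann. Inst. Fourier 16 (1966).
\bibitem{Do} R. G. Douglas, \emph{A new kind of index theorem}, in Analysis, Geometry and Topology of Elliptic Operators, World Scientific, 2006; arXiv:math/0507542.
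\bibitem{DJTY} R. G. Douglas, M. Jabbari, X. Tang and G. Yu, \emph{A new index theorem for monomial ideals by resolutions}, J. Funct. Anal. 275 (2018); arXiv:1708.05796.
\bibitem{DTY} R. G. Douglas, X. Tang and G. Yu, \emph{An analytic Grothendieck Riemann Roch theorem}, Adv. Math. 294 (2016).
\bibitem{EG} D. Eisenbud and S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984).
\bibitem{EE} M. Engli\v s and J. Eschmeier, \emph{Geometric Arveson--Douglas conjecture}, Adv. Math. 274 (2015).
\bibitem{EP} J. Eschmeier and M. Putinar, \emph{Spectral Decompositions and Analytic Sheaves}, Oxford University Press, 1996.
\bibitem{GW} K. Guo and K. Wang, \emph{Essentially normal Hilbert modules and $K$-homology}, Math. Ann. 340 (2008).
\bibitem{Ho} L. H\"ormander, \emph{Generators for some rings of analytic functions}, Bull. Amer. Math. Soc. 73 (1967).
\bibitem{Ja} M. Jabbari, \emph{Essential normality of Bergman modules over intersections of complex ellipsoids}, arXiv:2105.10970.
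\bibitem{JT} M. Jabbari and X. Tang, \emph{An index theorem for quotients of Bergman spaces on egg domains}, arXiv:2009.10788.
\bibitem{KKS} D. S. Kahn, J. Kaminker and C. Schochet, \emph{Generalized homology theories on compact metric spaces}, Michigan Math. J. 24 (1977).
\bibitem{Le1} R. N. Levy, \emph{Cohomological invariants for essentially commuting tuples of operators}, Funktsional. Anal. i Prilozhen. 17 (1983).
\bibitem{Le2} R. N. Levy, \emph{The Riemann--Roch theorem for complex spaces}, Acta Math. 158 (1987).
\bibitem{Ni} N. Nitsure, \emph{Construction of Hilbert and Quot schemes}, in Fundamental Algebraic Geometry, Amer. Math. Soc., 2005.
\bibitem{Se} G. Segal, \emph{Fredholm complexes}, Quart. J. Math. Oxford 21 (1970).
\bibitem{Sh} O. M. Shalit, \emph{Stable polynomial division and essential normality of graded Hilbert modules}, J. London Math. Soc. 83 (2011).
\bibitem{Zh} K. Zhu, \emph{Spaces of Holomorphic Functions in the Unit Ball}, Springer, 2005.
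\end{thebibliography}

\end{document}
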